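\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheoremstyle{runin}{9pt}{9pt}{}{}{\bfseries}{:}{ }{}
\theoremstyle{runin}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewenvironment{proof}[1][Proof]{\par\noindent{\bf #1:} }{\ $\blacksquare$\par\medskip}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Mon}{\operatorname{Mon}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\begin{center}
{\LARGE\bf Linearity of birational automorphism groups\\[2mm] of hyperk\"ahler manifolds}
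\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
{\bf Abstract}\\
Let $M$ be a compact irreducible hyperk\"ahler manifold of arbitrary deformation type. We prove that a finite index subgroup of the group $\Bir(M)$ of its bimeromorphic self-maps acts faithfully on $H^2(M,\Z)$. Hence $\Bir(M)$ is linear over $\Z$, residually finite and virtually torsion-free. More precisely, up to finite index, both $\Bir(M)$ and $\Aut(M)$ are retracts of finite index subgroups of right-angled Coxeter groups. The statements about $\Bir$ extend to singular projective primitive symplectic varieties.
\end{quote}

\tableofcontents

\section{Introduction}

\subsection{Finite kernels and linearity}

The groups $\Aut(M)\subset\Bir(M)$ of holomorphic and bimeromorphic automorphisms of a hyperk\"ahler manifold $M$ are usually studied through their action on $H^2(M,\Z)$. The kernel $K$ of this action is finite, and the image is computed by the Torelli theorem. In this way Oguiso showed that $\Bir(M)$ is almost abelian when $M$ is not projective (\cite{Og}). For projective $M$, Boissi\`ere and Sarti proved that $\Bir(M)$ is finitely generated (\cite{BS}), and Cattaneo and Fu that both groups are finitely presented and of type $FP_\infty$ (\cite{CF}). Kurnosov and Yasinsky showed that they are CAT(0) groups (\cite{KY}), and Kikuta that their actions on hyperbolic space are geometrically finite (\cite{Ki}).

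None of these properties is affected by a finite kernel. Linearity, residual finiteness and the existence of a torsion-free subgroup of finite index behave differently. For instance, Deligne found finite central extensions of $Sp(2g,\Z)$ which have none of the three (\cite{De}). So one may ask whether $\Bir(M)$ is linear, or whether some non-trivial element of $K$ can lie in all of its finite index subgroups.

There is nothing to prove when $K$ is trivial, as it is for K3 surfaces and their Hilbert schemes. But $K$ is non-trivial for generalized Kummer varieties (\cite{BNS}) and for O'Grady's sixfolds (\cite{MW}), and for an arbitrary deformation type we know of no answer in the literature. The aim of this paper is to give one.

\begin{theorem}\label{main}
Let $M$ be a hyperk\"ahler manifold. Then some finite index subgroup of $\Bir(M)$ acts faithfully on $H^2(M,\Z)$, and $\Bir(M)$ embeds in $GL(d,\Z)$ for some $d$. In particular, it is residually finite and virtually torsion-free.
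\end{theorem}

\begin{proof} Corollary \ref{cor-linear}. \end{proof}

This follows from a structure theorem. We call a group a {\bf virtual Coxeter retract} if one of its finite index subgroups is a retract of a finite index subgroup of a finitely generated right-angled Coxeter group.

\begin{theorem}\label{main2}
For any hyperk\"ahler manifold $M$, the groups $\Bir(M)$ and $\Aut(M)$ are virtual Coxeter retracts. So is $\Bir(X)$ for any projective primitive symplectic variety $X$.
\end{theorem}

\begin{proof} Corollaries \ref{cor-smooth} and \ref{cor-singular}. \end{proof}

The ample cone of a projective $M$ is cut out by hyperplanes orthogonal to lattice vectors of bounded square. We add further hyperplanes of this kind, and colour each of them by its normal vector modulo a large integer $N$. Neighbouring hyperplanes have inner products smaller than $N/2$, so their colours determine whether they meet. The colours then generate a right-angled Coxeter group, and a finite index subgroup of it retracts onto a congruence subgroup of the stabilizer of the cone. Finally, the cohomology class of the extension by $K$ is pulled back to the Coxeter group and killed there.

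The group-theoretic method has a long history. Retractions of this type go back to Scott (\cite{Sc}) and Agol, Long and Reid (\cite{ALR}). We use Sageev's construction (\cite{Sa}) and the canonical completion of Haglund and Wise (\cite{HW}). The closest work is that of Bergeron, Haglund and Wise (\cite{BHW}). They virtually embed arithmetic hyperbolic lattices of simplest type in right-angled Coxeter groups, prove virtual retraction theorems for cocompact lattices, and indicate an extension to lattices with cusps. Goodness and separability properties of these lattices are treated in \cite[Section 6]{KRS} and \cite{CRZ}, and the general theory of cubulations with cusps is developed in \cite{HrW} and \cite{GM}. One could also reach our results through that theory. We give instead a complete elementary proof of the statement we need, Theorem \ref{chamber}, cusps included. The new results are the ones on hyperk\"ahler manifolds and symplectic varieties.

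\begin{remark}
We do not prove that $K$ acts faithfully on the total cohomology $H^*(M)$, and we do not need this.
\end{remark}

\section{Hyperk\"ahler manifolds and Coxeter groups: basic results}

This section collects the results on automorphisms which we use, and the formal properties of virtual Coxeter retracts.

\subsection{Hyperk\"ahler manifolds}

\begin{definition}
In this paper, a {\bf hyperk\"ahler manifold} is a simply connected compact K\"ahler manifold $M$ such that $H^{2,0}(M)$ is spanned by a symplectic form.
\end{definition}

We write $q$ for the Beauville--Bogomolov--Fujiki form on $H^2(M,\Z)$. Bimeromorphic self-maps act on this lattice by Hodge isometries.

\begin{theorem}\label{kernel}
(\cite[Section 9]{Hu}) The action of $\Bir(M)$ on $H^2(M,\Z)$ has finite kernel.
\end{theorem}

\begin{theorem}\label{nonproj}
(\cite{Og}) If $M$ is not projective, then each of $\Bir(M)$ and $\Aut(M)$ has a finite index subgroup which maps onto some $\Z^r$ with finite kernel.
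\end{theorem}

Let $\Mon_\Hdg(M)$ be the group of monodromy operators on $H^2(M,\Z)$ which preserve the Hodge structure. When $M$ is projective, $\Pic(M)$ has signature $(1,n)$. For a lattice $L$ of this signature, $O^+(L)$ denotes the group of isometries preserving each component of the set of positive vectors.

\begin{theorem}\label{markman}
(\cite[Theorems 1.3, 6.18 and Lemma 6.23]{Ma}, based on \cite{Ve}) Let $M$ be projective.
\begin{description}
\item[(i)] The map $\Mon_\Hdg(M)\to O^+(\Pic(M))$ has finite kernel, and its image has finite index.
\item[(ii)] The group $\Mon_\Hdg(M)$ is the semidirect product of a normal subgroup generated by reflections and the image of $\Bir(M)$. In particular, this image is a retract of $\Mon_\Hdg(M)$.
\item[(iii)] The image of $\Aut(M)$ is the stabilizer of the ample cone in $\Mon_\Hdg(M)$.
\end{description}
\end{theorem}

The ample cone is described by the {\bf MBM classes} of Amerik and Verbitsky. We only need the following properties of the set $\Sigma$ of primitive MBM classes of type $(1,1)$.

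\begin{theorem}\label{mbm}
(\cite{AV1}, \cite{AV2}) Let $M$ be projective, with $b_2(M)\geq5$. The set $\Sigma\subset\Pic(M)$ is invariant under $\Mon_\Hdg(M)$, and the squares of its elements are negative and bounded. The ample cone is a connected component of the complement of $\bigcup_{v\in\Sigma}v^\bot$ in the positive cone of $\Pic(M)\otimes\R$.
\end{theorem}

\subsection{Right-angled Coxeter groups}

\begin{definition}
A {\bf right-angled Coxeter group} $W$ is given by a finite set of generators $S$, the relations $s^2=1$ for all $s\in S$, and the relations $st=ts$ for some pairs $s,t\in S$.
\end{definition}

For $S'\subset S$, the subgroup $W_{S'}$ generated by $S'$ is again a right-angled Coxeter group. It is a retract of $W$: send the other generators to $1$. The Tits representation of $W$ is faithful and is given by integer matrices. The next lemma is well known (compare \cite{Lo}); we recall the argument.

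\begin{lemma}\label{efface}
Let $U$ be a finite index subgroup of a right-angled Coxeter group $W$, let $A$ be a finite abelian group, and let $c\in H^k(U,A)$ with $k\geq1$. Then $c$ vanishes on a finite index subgroup of $U$.
\end{lemma}

\begin{proof}
This is clear if $k=1$ or if $W$ is finite. Otherwise we use induction on $|S|$. Choose non-commuting generators $s,t$. Then $W$ is the amalgam of $W_{S\setminus s}$ and $W_{S\setminus t}$ over $W_{S\setminus\{s,t\}}$, and $U$ acts on the Bass--Serre tree with finitely many orbits of vertices and edges. The stabilizers in $W$ are retracts of $W$. Hence any finite index subgroup of a stabilizer is its intersection with a finite index subgroup of $W$.

By induction, we can therefore find a normal finite index subgroup $U_1\subset U$ such that $c$ vanishes on all vertex stabilizers in $U_1$. In the Mayer--Vietoris sequence, $c|_{U_1}$ comes from classes of degree $k-1\geq1$ on the edge stabilizers. In the same way, these classes vanish on the edge stabilizers in a normal finite index subgroup $U_2\subset U_1$. The sequence is compatible with restriction, so $c|_{U_2}=0$.
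\end{proof}

\begin{proposition}\label{formal}
Let $G$ be a virtual Coxeter retract.
\begin{description}
\item[(i)] Finite index subgroups of $G$, groups containing $G$ with finite index, and retracts of $G$ are virtual Coxeter retracts.
\item[(ii)] Any class of positive degree in the cohomology of $G$ with coefficients in a finite module vanishes on a finite index subgroup.
\item[(iii)] If $E\to G$ is surjective with finite kernel, then $E$ is a virtual Coxeter retract.
\item[(iv)] $G$ embeds in $GL(d,\Z)$ for some $d$.
\end{description}
\end{proposition}

\begin{proof}
Let $G_1\subset G$ and $W_1\subset W$ be of finite index, with $G_1\subset W_1$, and let $\rho:W_1\to G_1$ be a retraction.

(i) A finite index subgroup $G_2\subset G_1$ is a retract of $\rho^{-1}(G_2)$. This gives the first assertion, and the second is obvious. If $r:G\to R$ is a retraction and $R_1=R\cap G_1$, then $R_1$ is a retract of $G_2=G_1\cap r^{-1}(R_1)$.

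(ii) After shrinking $G_1$, we may assume that it acts trivially on the module. Let $c$ be the restriction of our class to $G_1$. By Lemma \ref{efface}, $\rho^*c$ vanishes on a finite index subgroup $W_2\subset W_1$. Then $c$ vanishes on $G_1\cap W_2$.

(iii) The centralizer of the kernel has finite index in $E$, so by (i) we may assume that the extension is central. By (ii), it splits over a finite index subgroup of $G$. This subgroup lifts to a finite index subgroup of $E$.

(iv) Restrict the Tits representation to $G_1$ and induce it to $G$.
\end{proof}

\begin{remark}\label{abelian}
The group $\Z^r$ has finite index in a product of infinite dihedral groups, so it is a virtual Coxeter retract.
\end{remark}

\section{Walls and retractions}

The first three subsections are devoted to the following theorem. The last one applies it to automorphisms.

\begin{theorem}\label{chamber}
Let $(L,q)$ be a lattice of signature $(1,n)$, $n\geq2$, and $\Hy$ a component of $\{p\in L\otimes\R\mid q(p,p)=1\}$. Let $\Lambda\subset O^+(L)$ be a finite index subgroup, and $\Sigma\subset L$ a $\Lambda$-invariant set, possibly empty, of vectors whose squares are negative and bounded. Let $C$ be a component of $\Hy\setminus\bigcup_{v\in\Sigma}v^\bot$. Then the stabilizer of $C$ in $\Lambda$ is a virtual Coxeter retract.
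\end{theorem}

\subsection{Walls of bounded square and their colours}

A {\bf cusp} is a primitive isotropic vector $e\in L$ such that $q(e,\cdot)>0$ on $\Hy$. We use the standard facts of reduction theory. There are finitely many $\Lambda$-orbits of cusps, possibly none. For each $t>0$, the group $\Lambda$ acts cocompactly on the complement of the horoballs $\{q(e,\cdot)<t\}$. For $t=1/2$ these horoballs are disjoint, and we denote their complement by $\Hy_0$.

At a cusp $e$ we use the upper half-space model $\R^{n-1}\times\R_{>0}$, with $e$ at infinity and with height $1/q(e,\cdot)$. The stabilizer of $e$ in $\Lambda$ acts cocompactly on $\R^{n-1}$. For a negative vector $v\in L$, the hyperplane $v^\bot$ is vertical if $q(v,e)=0$. Otherwise it is a hemisphere of radius $\sqrt{|q(v,v)|}/|q(v,e)|$.

Fix a large number $b$. A {\bf wall} is a hyperplane $v^\bot\subset\Hy$, where $v\in L$ and $-b^2\leq q(v,v)<0$. Its {\bf normal vectors} are the two primitive vectors proportional to $v$. The walls form a locally finite $\Lambda$-invariant family. At any cusp, the non-vertical walls have radius at most $b$. We choose $b$ so that the following conditions hold.
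\begin{description}
\item[(a)] The normal vectors span $L\otimes\R$, and $v^\bot$ is a wall for each $v\in\Sigma$. We call the latter the {\bf $\Sigma$-walls}.
\item[(b)] At each cusp, the Euclidean normals to the vertical walls span $\R^{n-1}$.
\item[(c)] Let $\gamma$ be a unit speed geodesic with $\gamma(0)\in\Hy_0$, and $\tau:\Hy\to\R$ the orthogonal projection to $\gamma$. Then some wall strictly separates the closures of $\{\tau\leq-1\}$ and $\{\tau\geq1\}$ in $\Hy\cup\partial\Hy$.
\end{description}
Conditions (a) and (b) clearly hold for large $b$. For a given $\gamma$, a rational hyperplane close to $\{\tau=0\}$ has the property in (c), and it also serves for all nearby geodesics. Since $\Hy_0/\Lambda$ is compact, (c) holds for large $b$ as well.

At each cusp, the vertical walls form finitely many parallel families, and each family is periodic. Two distinct walls {\bf cross} if they meet in $\Hy$. Two walls are {\bf neighbours} unless they lie in opposite open half-spaces of a third wall. In particular, crossing walls are neighbours.

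\begin{lemma}\label{separate}
Any two distinct cusps are strictly separated by a wall. Moreover, there is $B\geq b^2$ such that $|q(v,v')|\leq B$ for the normal vectors of any two neighbours.
\end{lemma}

\begin{proof}
A geodesic joining two cusps meets $\Hy_0$, so the first assertion follows from (c). For walls at distance at most $d$ we have $|q(v,v')|\leq b^2\cosh d$. It remains to separate two walls $H,H'$ whose distance $d$ is large enough.

Let $[a,a']$ be their common perpendicular, and remove a unit segment from each end. If the rest meets $\Hy_0$, apply (c). Otherwise the rest lies in one horoball. In the coordinates at its cusp, $[a,a']$ then reaches a height $h$ which tends to infinity with $d$. The two walls are not both vertical, since $d>0$.

Suppose that both are hemispheres. Then $a$ and $a'$ have height at most $b$, so their horizontal distance is at least $2\sqrt{h^2-b^2}$. The projections of $H$ and $H'$ to $\R^{n-1}$ have diameter at most $2b$. By (b) and periodicity, a vertical wall separates them when $h$ is large.

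Suppose that $H$ is vertical. Then $[a,a']$ is an arc of a semicircle with top point $a$, lying in a plane orthogonal to $H$. The Euclidean distance from $H'$ to $H$ is thus at least $\sqrt{h^2-b^2}-2b$, and for large $h$ a wall parallel to $H$ separates them. All bounds are uniform, because there are finitely many orbits of cusps.
\end{proof}

Fix an integer $N>2B$, $N\geq3$. Let $\Gamma\subset\Lambda$ be the subgroup acting trivially on $L/NL$, and $G\subset\Gamma$ the stabilizer of $C$. It has finite index in the stabilizer of $C$ in $\Lambda$. The stabilizer $\Gamma_e$ of a cusp acts trivially on the definite lattice $e^\bot/e$, since $N\geq3$. Thus it acts on $\R^{n-1}$ as a lattice of translations.

\begin{definition}
The {\bf colour} of a wall is the image of its pair of normal vectors in $L/NL$. Two colours are {\bf linked} if they are the colours of some pair of crossing walls.
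\end{definition}

There are finitely many colours, and $\Gamma$ preserves the colour of every wall.

\begin{lemma}\label{colours}
Distinct neighbours have distinct colours. If their colours are linked, they cross.
\end{lemma}

\begin{proof}
Suppose that distinct neighbours have normal vectors $v\equiv v'$ modulo $N$. The numbers $q(v,v)$, $q(v,v')$, $q(v',v')$ are congruent modulo $N$ and bounded by $B$ in absolute value, so they are equal. Hence $u=(v'-v)/N\in L$ is non-zero, isotropic and orthogonal to $v$. The vector $v+u$ has the same square as $v$, so it defines a wall. The function $q(v+u,\cdot)$ equals $q(u,\cdot)$ on $v^\bot$ and $(1-N)q(u,\cdot)$ on $(v')^\bot$. As $q(u,\cdot)$ has constant sign on $\Hy$, this wall separates our neighbours, a contradiction.

If the colours of two neighbours are linked, their Gram matrix is congruent modulo $N$ to that of two crossing walls, for a suitable choice of signs. Both matrices have entries bounded by $B$, so they coincide. Two walls cross exactly when their Gram matrix is negative definite.
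\end{proof}

Let $W$ be the right-angled Coxeter group generated by the colours, in which linked colours commute. We shall show that $G$ is a retract of a finite index subgroup of $W$.

\subsection{The action of the Coxeter group}

\begin{definition}
(Compare \cite{Sa}.) An {\bf orientation} $x$ assigns to each wall $H$ one of its open half-spaces $x(H)$. A point $p$ lying on no wall defines the orientation $x_p$ by the half-spaces containing $p$. A {\bf vertex} is an orientation whose half-spaces intersect pairwise, and which differs from some (hence any) $x_p$ on finitely many walls. A wall is {\bf reversible} at a vertex $x$ if changing $x$ on this wall alone gives a vertex.
\end{definition}

\begin{lemma}\label{flips}
Let $H\neq H'$ be reversible at $x$. Then their colours are distinct. If these colours are linked, reversing both walls gives a vertex.
\end{lemma}

\begin{proof}
Suppose that a wall $H''$ separates $H$ from $H'$. Then $x(H'')$ misses one of them, say $H$. It is therefore disjoint from one of the half-spaces of $H$, so $H$ is not reversible. Thus $H$ and $H'$ are neighbours, and Lemma \ref{colours} applies. When both are reversed, the only pair of half-spaces left to check is the pair of new ones. These intersect if the walls cross.
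\end{proof}

\begin{lemma}\label{free}
The stabilizer of $x_p$ in $\Gamma$ is trivial.
\end{lemma}

\begin{proof}
Suppose that $g\in\Gamma$ fixes a vertex. By Lemma \ref{flips}, it preserves each wall reversible at this vertex, and so it fixes the vertices obtained by reversing them. Moving along generic paths starting at $p$, we see that $g$ preserves all walls. Hence $gv=\pm v$ for each normal vector $v$. As $v$ is primitive and $gv\equiv v$ modulo $N\geq3$, the sign is $+$. By (a), $g=1$.
\end{proof}

Let $V$ be the set of vertices $x$ such that $x(H)\supset C$ for all $\Sigma$-walls $H$. If $g\in\Gamma$ and both $x$ and $gx$ belong to $V$, then $C$ and $gC$ lie on the same side of each $\Sigma$-wall. Therefore
\begin{equation}\label{same}
x\in V,\quad g\in\Gamma,\quad gx\in V\quad\Longrightarrow\quad g\in G.
\end{equation}

Let $s$ be a colour and $x\in V$. If some wall of colour $s$, other than a $\Sigma$-wall, is reversible at $x$, let $sx\in V$ be the result of reversing it. This wall is unique by Lemma \ref{flips}. If there is no such wall, put $sx=x$.

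\begin{lemma}\label{action}
This defines an action of $W$ on $V$ which commutes with $G$.
\end{lemma}

\begin{proof}
Each $s$ acts as an involution commuting with $G$. Let $s,t$ be linked. If both fix $x$, then $stx=tsx$. If both move $x$, then $stx=tsx$ is obtained by reversing both walls. Suppose that $s$ moves $x$ and $t$ fixes it. If $t$ moved $sx$, then Lemma \ref{flips}, applied at $sx$, would show that the same wall of colour $t$ is reversible at $x$. So $t$ fixes $sx$, and again $stx=tsx$.
\end{proof}

\subsection{Cusps and construction of the retraction}

The quotient $V/G$ may be infinite. We first show that this only happens because of the cusps, as in \cite{HrW}, and then correct it.

For a cusp $e$, let $V_e\subset V$ be the set of vertices which choose the exterior of every hemispherical wall in the coordinates at $e$. By Lemma \ref{separate}, these sets are pairwise disjoint. Let $U_e\subset V_e$ be the set of $x$ for which some point of $\R^{n-1}$ lies within Euclidean distance $b$ of the projection of $x(H)$, for all vertical walls $H$.

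\begin{lemma}\label{core}
\begin{description}
\item[(i)] The set $U_e$ contains every vertex $x_p\in V_e$, and every $x\in V_e$ at which a non-vertical wall is reversible. If $V_e$ is non-empty, so is $U_e$.
\item[(ii)] The group $G$ has finitely many orbits on $\bigcup_eU_e$ and on $V\setminus\bigcup_eV_e$.
\end{description}
\end{lemma}

\begin{proof}
(i) For $x_p$, use the projection of $p$. If a hemisphere is reversible at $x$, its interior meets all vertical half-spaces of $x$, and we use its centre. If $V_e\neq\emptyset$, then $C$ is an intersection of vertical half-spaces and exteriors of hemispheres. So it contains a generic point $p$ of height greater than $b$, and $x_p\in U_e$.

(ii) The point in the definition of $U_e$ can be moved by $\Gamma_e$ into a fixed compact set, which leaves finitely many choices for the vertical half-spaces. So $\bigcup_eU_e$ meets finitely many $\Gamma$-orbits, and we conclude by \eqref{same}.

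Next we show that for every vertex $x$ some point $p\in\Hy$ lies within a universal distance $r$ of all half-spaces $x(H)$. Choose $\delta$ such that hyperbolic triangles are $\delta$-thin, and such that a corner of angle at least $\pi/2$ is within $\delta$ of the opposite side. Fix a generic $o\in\Hy$. Only finitely many half-spaces of $x$ miss $o$. Let $A$ be the closure of a half-space of $x$ farthest from $o$, and $p$ its point nearest to $o$. If $p=o$, we are done. Otherwise, let $A'$ be the closure of any half-space of $x$, let $p'$ be its point nearest to $o$, and take $z\in A\cap A'$. Then $p$ is within $\delta$ of $[o,z]$, hence within $2\delta$ of $[p',z]\cup[o,p']$. The first segment lies in $A'$. If $p$ is within $2\delta$ of the second, then $d(p,p')\leq4\delta$, because $d(o,p')\leq d(o,p)$. So $r=4\delta$ works.

Let $x\in V$. If $p$ has height greater than $b\exp(r)$ at some cusp $e$, it is farther than $r$ from the interior of every hemispherical wall, and $x\in V_e$. Otherwise an element of $\Gamma$ moves $p$ into a fixed ball $Z$. The corresponding translate of $x$ chooses the side containing $Z$ for each wall at distance greater than $r$ from $Z$, which leaves finitely many possibilities. We conclude by \eqref{same} again.
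\end{proof}

Let us describe a non-empty $V_e$. In each parallel family of vertical walls, a vertex points towards one of the gaps between consecutive walls, and these gaps are indexed by $\Z$. Conversely, any choice of one gap in each family, together with the exteriors of all hemispheres, is a vertex. If a family contains $\Sigma$-walls, they occur in it periodically, and membership in $V$ confines the gap to a finite interval. The other families are unconstrained. Thus
\[
V_e=F\times\Z^m,
\]
where $F$ is a product of finite intervals. Reversing a vertical wall changes one coordinate by $\pm1$. We give $V_e$ the $\ell^1$-distance in these coordinates. By Lemma \ref{core} (i), a generator of $W$ can enter or leave $V_e$ only at a point of $U_e$.

The stabilizer $G_e$ of $e$ in $G$ shifts each coordinate. It therefore acts trivially on $F$, and on $\Z^m$ through a subgroup $P_e$ of translations. By Lemma \ref{core} (ii), $U_e$ is a finite union of $P_e$-orbits. The colours in each family are periodic, so the translations which preserve the colours of all unit steps have finite index in $\Z^m$. Choose a group $T_e$ of such translations with
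\[
T_e\cap P_e=0,\qquad [\Z^m:T_e+P_e]<\infty.
\]
Replacing $T_e$ by a large multiple, we may assume that
\begin{equation}\label{far}
\operatorname{dist}(U_e,U_e+t)>8\quad\text{for all non-zero } t\in T_e.
\end{equation}
We make this choice for one cusp in each $G$-orbit and transport it by $G$. This is consistent, since $G_e$ commutes with translations.

Let $\overline V$ be obtained from $V$ by replacing each $V_e$ with $V_e/T_e$, and write $[x]$ for the class of $x$. By Lemma \ref{core}, there are finitely many $G$-orbits of cusps with $V_e\neq\emptyset$, and finitely many orbits outside the sets $V_e$. Each $V_e/(T_e+P_e)$ is finite. Hence $\overline V/G$ is finite.

Call $x\in V$ {\bf admissible} unless $x\in U_e+t$ for some cusp $e$ and some non-zero $t\in T_e$. By \eqref{far}, all points of $U_e$ are admissible. In particular, so are the vertices $x_p$ with $p\in C$.

\begin{proposition}\label{closing}
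The formula $s[x]=[sx]$, for admissible $x$, defines an action of $W$ on $\overline V$ which commutes with $G$.
\end{proposition}

\begin{proof}
A class outside the sets $V_e$, or meeting some $U_e$, has exactly one admissible representative. If a class lies in $V_e\setminus U_e$, all its representatives are admissible, and only vertical walls are reversible at them. Then $s(x+t)=sx+t$ for $t\in T_e$. So the formula gives well-defined maps, and they commute with $G$.

The defining relations of $W$ have length at most 4. By Lemma \ref{action}, it suffices to find in each class a representative $x$ such that $wx$ is admissible for all words $w$ of length at most 4.

If the class lies in $V_e$ at distance greater than 4 from $U_e$, any representative works: the points $wx$ stay in $V_e$, and their classes miss $U_e$. Otherwise, choose $x$ outside all the sets $V_e$, or within distance 4 of some $U_e$. Whenever $wx$ belongs to some $V_{e'}$, it is then within distance 8 of $U_{e'}$. By \eqref{far}, it is admissible.
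\end{proof}

\begin{proof}[Proof of Theorem \ref{chamber}. Step 1]
Fix $p\in C$ lying on no wall, and put $\xi=[x_p]$. Its stabilizer in $G$ is trivial. Indeed, if $[x_{gp}]=[x_p]$, then $x_{gp}=x_p$ by Lemma \ref{core} (i) and \eqref{far}, and Lemma \ref{free} applies.

Let $W_1\subset W$ be the stabilizer of the image of $\xi$ in the finite set $\overline V/G$. It has finite index. For $w\in W_1$ there is a unique $\rho(w)\in G$ with $w\xi=\rho(w)^{-1}\xi$. Since the two actions commute, $\rho:W_1\to G$ is a homomorphism.

\medskip\noindent{\bf Step 2:}
Let $a,a'\in C$ lie on no wall. Join them by a generic path in $C$, let $s_1,\dots,s_k$ be the colours of the walls it crosses, and put $w(a',a)=s_k\cdots s_1\in W$.

This element does not depend on the path. Indeed, $C$ is convex, and a generic homotopy changes the word in two ways. It may insert or delete a pair $ss$. It may also move the path across a codimension two intersection of walls. The walls containing this intersection cross pairwise, so their colours commute. A small loop around the intersection meets each of them twice, and so it gives the trivial element.

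Consequently, $w(a'',a')w(a',a)=w(a'',a)$, and $w(ga',ga)=w(a',a)$ for $g\in G$. It follows that
\[
\iota:G\to W,\qquad \iota(g)=w(g^{-1}p,p),
\]
is a homomorphism.

\medskip\noindent{\bf Step 3:}
A generic path in $C$ crosses no $\Sigma$-wall. The vertices $x_a$ along it are admissible, and consecutive ones differ by reversing the wall crossed. Therefore $\iota(g)\xi=g^{-1}\xi$. This means that $\iota(G)\subset W_1$ and $\rho\circ\iota=\mathrm{id}$, so $G$ is a retract of $W_1$.
\end{proof}

\subsection{Linearity of birational automorphism groups}

\begin{corollary}\label{cor-smooth}
For any hyperk\"ahler manifold $M$, the groups $\Bir(M)$ and $\Aut(M)$ are virtual Coxeter retracts.
\end{corollary}

\begin{proof}
For non-projective $M$, combine Theorem \ref{nonproj}, Remark \ref{abelian} and Proposition \ref{formal}. Let $M$ be projective. By Theorems \ref{kernel} and \ref{markman} (i), both groups act on $L=\Pic(M)$ with finite kernel. If $\rk L\leq2$, then $O(L)$ is finite or virtually cyclic, and we conclude in the same way.

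Assume that $\rk L\geq3$, so that $b_2(M)\geq5$. Let $\Lambda\subset O^+(L)$ be the image of $\Mon_\Hdg(M)$. By Theorem \ref{chamber} with $\Sigma=\emptyset$, it is a virtual Coxeter retract. We now apply Proposition \ref{formal} three times. The property passes from $\Lambda$ to its finite extension $\Mon_\Hdg(M)$. It then passes to the image of $\Bir(M)$, which is a retract by Theorem \ref{markman} (ii). Finally, it passes to the finite extension $\Bir(M)$ of this image.

For $\Aut(M)$, take $\Sigma$ as in Theorem \ref{mbm}, and let $C$ be the intersection of the ample cone with $\Hy$. By Theorem \ref{markman} (iii), $\Aut(M)$ maps onto the stabilizer of $C$ in $\Lambda$, with finite kernel. Theorem \ref{chamber} and Proposition \ref{formal} (iii) finish the proof.
\end{proof}

\begin{corollary}\label{cor-linear}
The group $\Bir(M)$ embeds in some $GL(d,\Z)$, and a finite index subgroup of it acts faithfully on $H^2(M,\Z)$.
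\end{corollary}

\begin{proof}
The embedding is given by Proposition \ref{formal} (iv). The matrices congruent to the identity modulo 3 form a torsion-free subgroup of finite index in $GL(d,\Z)$. This subgroup meets the finite kernel of Theorem \ref{kernel} trivially.
\end{proof}

\begin{remark}
By Proposition \ref{formal} (ii) and Serre's criterion (\cite[I.2.6]{Se}), the groups $\Bir(M)$ and $\Aut(M)$ are also {\bf good}: with finite coefficients, they have the same cohomology as their profinite completions.
\end{remark}

A projective {\bf primitive symplectic variety} is a normal projective variety $X$ with rational singularities and $H^1(X,\mathcal O_X)=0$, such that the holomorphic 2-forms on its smooth locus are spanned by a symplectic form. When $X$ is $\mathbb Q$-factorial and terminal with $b_2(X)\geq5$, parts (i) and (ii) of Theorem \ref{markman} hold for the monodromy of locally trivial deformations. Part (i) follows from the finite index theorem for this monodromy group (\cite[Section 8]{BL}), and part (ii) is proved in \cite[Section 5]{LMP}.

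\begin{corollary}\label{cor-singular}
Let $X$ be a projective primitive symplectic variety. Then $\Bir(X)$ is a virtual Coxeter retract. In particular, it is linear over $\Z$.
\end{corollary}

\begin{proof}
Replace $X$ by a $\mathbb Q$-factorial terminalization (\cite{BCHM}). This is again a primitive symplectic variety, with the same group $\Bir$. Birational self-maps are now isomorphisms in codimension one, so those fixing an ample class are automorphisms. They form a finite group, since $X$ is not uniruled and $H^1(X,\mathcal O_X)=0$. Thus $\Bir(X)$ acts on the Picard lattice with finite kernel, and the argument for $\Bir(M)$ in Corollary \ref{cor-smooth} applies without change.
\end{proof}

\end{document}
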